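\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools,enumitem}

\newtheorem{theo}{Theorem}
\newtheorem{corom}{Corollary}
\newtheorem{ques}{Question}
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[lemm]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}\newcommand{\ZZ}{\mathbb Z}\newcommand{\DD}{\mathbb D}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathsf K}\newcommand{\eps}{\varepsilon}
\newcommand{\uu}{\mathrm{uu}}\newcommand{\cc}{\mathrm c}\newcommand{\sss}{\mathrm{ss}}
\newcommand{\un}{\mathrm u}\newcommand{\st}{\mathrm s}
\newcommand{\wed}{\mathord{\wedge}}
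\DeclareMathOperator{\Diff}{Diff}\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\df}{def}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\cond}{cond}\DeclareMathOperator{\inte}{int}

\begin{document}

\title[Multiple zero Lyapunov exponents]{Robustness and fragility of multiple zero Lyapunov exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bochi, Bonatti and D\'iaz proved that, $C^1$-openly and densely, a robust cycle yields an ergodic measure of positive entropy with a zero Lyapunov exponent. We determine how many exponents can vanish robustly.

Suppose that a chain recurrence class persistently contains saddles of indices $a<b$ and has no domination between these indices. We show that a $C^1$-small perturbation creates in it a $C^{1+\alpha}$-robust partially hyperbolic set of positive entropy, with center of dimension $b-a$, along which all iterates of the derivative are uniformly bounded. In dimension $d$ this gives up to $d-2$ zero exponents, which is optimal for positive entropy.

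In the $C^1$ topology, multiplicity one cannot be improved. For a dense set of $C^1$ diffeomorphisms, every ergodic measure has simple Lyapunov spectrum, except for finitely many measures carried by hyperbolic periodic orbits.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{General context}
Let $M$ be a closed manifold of dimension $d$. Measures are always probabilities, and the Lyapunov exponents of an ergodic measure are written $\chi_1\ge\dots\ge\chi_d$. The spectrum is \emph{simple} if they are distinct. The \emph{index} of a hyperbolic periodic point is its unstable dimension. The index of a dominated splitting is the dimension of the dominating bundle.

Zero exponents cannot always be perturbed away. This was shown for skew-products in \cite{GIKN} and for $C^1$-open sets of diffeomorphisms in \cite{KN}. D\'iaz and Gorodetski \cite{DG} found nonhyperbolic ergodic measures in $C^1$-generic homoclinic classes containing saddles of different indices. The main theorem of Bochi, Bonatti and D\'iaz \cite{BBD2} replaces ``generic'' by ``open and dense'', and produces a compact set of positive entropy on which a center exponent vanishes uniformly. Later works describe the supports \cite{BZ,BDK} and the entropies \cite{DGRZ} of such measures.

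Each of these robust results makes a single exponent vanish. For iterated function systems, all the fiber exponents can vanish robustly \cite{BBD1}. This led to the following problem, see \cite{BBD1}, \cite[\S1.5]{BBD2} and \cite[Question~1]{WZ}.

\begin{ques}\label{q.1}
Is there an open set of diffeomorphisms having ergodic measures with more than one zero exponent? How large, and how common, can the multiplicity be?
\end{ques}

The closest earlier result is due to Wang and Zhang \cite{WZ}. They obtain several zero exponents for $C^1$-\emph{generic} diffeomorphisms, in homoclinic classes that lack the relevant dominated splittings. See also \cite{DGWY} for the Lyapunov spectra of generic classes. These measures are built by periodic approximation, and therefore have zero entropy \cite{KL}.

We show that the answer to Question~\ref{q.1} is positive in every $C^r$ topology with $r>1$, and negative in the $C^1$ topology.

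\subsection{Main results}
For integers $0<a<b<d$, an \emph{$(a,b)$-set} is a compact invariant set $K$ with positive topological entropy and a partially hyperbolic splitting
$$
T_KM=E^\uu\oplus E^\cc\oplus E^\sss,\qquad \dim E^\uu=a,\quad \dim E^\cc=b-a,
$$
where $E^\uu$ is uniformly expanded and $E^\sss$ is uniformly contracted.

\begin{theo}\label{t.main}
Let $\cU\subset\Diff^1(M)$ be open. Assume that each $f\in\cU$ has hyperbolic periodic points $p_f$, $q_f$ of indices $i_p>i_q$, varying continuously with $f$ and lying in one chain recurrence class $C_f$. Let $i_q\le a<b\le i_p$, and assume that no class $C_f$, $f\in\cU$, has a dominated splitting of an index $j$ with $a<j<b$.
\begin{enumerate}[label=\upshape(\alph*)]
\item Given $\eps>0$, every $f$ in a $C^1$-open and dense subset of $\cU$ has an $(a,b)$-set $K\subset C_f$ on which $\frac1n\log|\det Df^n|_{E^\cc}|\to0$ uniformly, and whose center exponents all lie in $[-\eps,\eps]$.
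\item There is a $C^1$-dense subset $\cD\subset\cU$ of $C^\infty$ diffeomorphisms such that, for each $r>1$, every $f$ in a $C^r$-neighborhood of $\cD$ has an $(a,b)$-set $K\subset C_f$ with
$$
\sup_{x\in K}\ \sup_{n\in\ZZ}\ \|Df^n|_{E^\cc_x}\|<\infty .
$$
In particular $f$ has an ergodic measure of positive entropy with $\chi_{a+1}=\dots=\chi_b=0$.
\end{enumerate}
\end{theo}

When $b=a+1$ the assumption on domination is empty, and part (a) is \cite[Theorem~2]{BBD2}. The assumption is necessary for (b), since a dominated splitting of index $j$ forces $\chi_j>\chi_{j+1}$.

One would like to take $\eps=0$ in (a), or $r=1$ in (b). Our second result shows that, for $b-a\ge2$, this fails in every nonempty open set.

\begin{theo}\label{t.simple}
There is a dense subset of $\Diff^1(M)$ whose elements have the following property: every ergodic measure has simple Lyapunov spectrum, except for finitely many measures, which are carried by hyperbolic periodic orbits. For these diffeomorphisms, no ergodic measure has two zero exponents.
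\end{theo}

\begin{corom}\label{c.mult}
Let $d\ge3$. Denote by $m(r)$ the largest $k$ for which some nonempty open subset of $\Diff^r(M)$ consists of maps having an ergodic measure with positive entropy and $k$ zero exponents. Then $m(1)=1$, and $m(r)=d-2$ for every $r>1$.
\end{corom}

\subsection{A criterion for bounded center derivatives}
Theorem~\ref{t.main} rests on an explicit mechanism, the \emph{covering configuration} of Definition~\ref{d.cov}. It consists of finitely many affine returns to a box, whose center parts can steer both a point and a frame. Each nearby map $g$ has a set $\hat\Lambda_g$ of orbits that follow these returns.

\begin{theo}\label{t.criterion}
Suppose that $g_0$ has an $\eps$-covering configuration of type $(a,b)$, and let $\alpha>0$. Every $g$ that is $C^1$-close to $g_0$ has a chain transitive $(a,b)$-set in $\hat\Lambda_g$ with the properties in Theorem~\ref{t.main}\textup{(a)}. Every $g$ that is $C^{1+\alpha}$-close to $g_0$ has one with the property in Theorem~\ref{t.main}\textup{(b)}.
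\end{theo}

\subsection{Discussion on the methods}
Covering configurations are higher-dimensional versions of the perturbed spawners of \cite{BD,BBD2}. The idea of imposing a covering condition on frames comes from the quasi-conformal blenders of Fakhari, Nassiri and Rajabzadeh \cite{FNR}. For cocycles over shifts, Nassiri, Rajabzadeh and Reshadat obtained H\"older-stable quasiconformal orbits, and Bochi showed that $C^0$-generic cocycles have none; see \cite{Bo} for both results. The absence of such orbits does not by itself exclude equal exponents.

Theorem~\ref{t.simple} is a dynamical relative of Millionshchikov's theorem on the density of integrally separated linear systems \cite{Mi}. There are two additional difficulties.

First, the derivative of a diffeomorphism cannot be changed freely on an open set. A fine corrugation adds a rank one map $R$ at some points and $-R$ at others, and an orbit may see either sign. This leads to a game, in which we choose $R$ and an opponent chooses the sign. It corresponds to the laminates of convex integration \cite{MS}. Small-scale perturbations were used to create large derivatives in \cite{BCW}.

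Second, a corrugation fails near its folds. We put the folds in general position, as in Lindenstrauss's small boundary theorem \cite{Li}, so that they have small mass for \emph{all} invariant measures. We then repeat the construction with smaller and smaller amplitudes, and bound the total loss.

The density in Theorem~\ref{t.main}(b) is only in the $C^1$ topology. We do not settle the dichotomy between hyperbolicity and robust zero exponents asked for in \cite[Question~1]{BBD2}.

\subsection{Organization of the paper}
Section~\ref{s.cov} proves Theorem~\ref{t.criterion}, and Section~\ref{s.create} deduces Theorem~\ref{t.main}. The remaining sections are independent of these two. Section~\ref{s.game} studies the game, Section~\ref{s.real} realizes its strategies by diffeomorphisms, and Section~\ref{s.limit} proves Theorem~\ref{t.simple}.

\section{Covering configurations: proof of Theorem~\ref{t.criterion}}\label{s.cov}

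Put $k=b-a$ and use coordinates $(u,z,s)\in\RR^a\times\RR^k\times\RR^{d-b}$. Let $\DD^n$ be the closed unit ball of $\RR^n$, and define the compact sets
$$
\cG=\{G\in \mathrm{GL}(k,\RR):\|G^{\pm1}\|\le2\},\qquad \cK=\DD^k\times\cG .
$$
Both are invariant under the left action of $\mathrm O(k)$. We may assume $\eps<1/10$.

\begin{defi}[Covering configuration]\label{d.cov}
An \emph{$\eps$-covering configuration of type $(a,b)$} for a $C^\infty$ diffeomorphism $g_0$ consists of a box $\cQ=\DD^a\times2\DD^k\times\DD^{d-b}$ in a smooth chart, and finitely many disjoint \emph{legs} $\cL_\iota=I_\iota\times2\DD^k\times\DD^{d-b}$ with $I_\iota\subset\inte\DD^a$. Each leg has a return time $\ell_\iota\ge1$ and a color, $0$ or $1$. We require:
\begin{enumerate}[label=(C\arabic*)]
\item $g_0^t(\cL_\iota)\cap\cQ=\varnothing$ for $0<t<\ell_\iota$, and on a neighborhood of $\cL_\iota$,
$$
g_0^{\ell_\iota}(u,z,s)=\big(A^\un_\iota(u),\,H_\iota z+t_\iota,\,A^\st_\iota(s)\big),\qquad \|H_\iota^{\pm1}\|<e^\eps .
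$$
The affine map $A^\un_\iota$ expands by a factor at least $10$ and sends $I_\iota$ onto $\DD^a$. The affine map $A^\st_\iota$ contracts by a factor at least $10$ and sends $\DD^{d-b}$ into its interior.
\item For each color and each $(z,G)\in\cK$, some leg of that color satisfies $(H_\iota z+t_\iota,H_\iota G)\in\inte\cK$.
\end{enumerate}
\end{defi}

\subsection{Discs and the center cocycle}
By compactness there is $0<\kappa<1/10$ such that the leg in (C2) can be chosen with the $10\kappa$-neighborhood of $(H_\iota z+t_\iota,H_\iota G)$ inside $\cK$. Enlarge each ellipsoid $I_\iota$ slightly, obtaining legs $\cL_\iota^+$.

For $g$ close to $g_0$ in the $C^1$ topology, let $F=g^{\ell_\iota}$ on $\cL^+_\iota$. Let $\Lambda$ be the maximal $F$-invariant set in the union of the legs, and $\hat\Lambda_g$ its $g$-orbit. By the cone criterion, $\hat\Lambda_g$ is partially hyperbolic, and on $\Lambda$ the bundles are close to the coordinate planes.

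A \emph{disc} is the graph $\Gamma$ of a $\kappa$-Lipschitz map $\DD^a\to\RR^k\times\DD^{d-b}$. Write $z(\Gamma)$ for its $z$-coordinate at $u=0$, and call $\Gamma$ \emph{admissible} if $|z(\Gamma)|\le1$. Suppose that $g$ is close enough to $g_0$ and $\Gamma$ is admissible. By the graph transform, $F$ expands distances on $\Gamma\cap\cL^+_\iota$ by a factor at least $2$, and the image contains a disc $\Gamma^\iota$ with
\begin{equation}\label{e.disc}
|z(\Gamma^\iota)-H_\iota z(\Gamma)-t_\iota|\le2\kappa .
\end{equation}

For $x\in\Lambda$, let $A(x)\in\mathrm{GL}(k,\RR)$ be $DF|_{E^\cc_x}$ read through the projection to the $z$-plane. Extend $A$ continuously to the legs, so that $\|A-H_\iota\|\le\eps'$ on $\cL^+_\iota$, where $\eps'\to0$ as $g\to g_0$. We assume that $\eps'\le\kappa$ and $\|A^{\pm1}\|\le e^\eps$. Then the center exponents on $\hat\Lambda_g$ lie in $[-\eps,\eps]$.

\subsection{The $C^1$ statement}
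We use the following form of \cite[Theorem~4]{BBD2}. Let $F$ be a continuous map of a metric space and $\varphi$ a continuous function on a compact set $Y$. Let $\mathfrak F^+,\mathfrak F^-$ be nonempty families of compact subsets of $Y$. Suppose that $\pm\varphi$ exceeds a positive constant on the members of $\mathfrak F^\pm$, that $F$ uniformly expands distances on each member, and that the image of each member contains a member of each family. Then $Y$ contains a compact forward invariant set of positive entropy on which the Birkhoff averages of $\varphi$ tend uniformly to zero.

Extend our $F$ continuously to $\RR^d$ and take $\varphi=\log|\det A|$. Let $\mathfrak F^\pm$ consist of the sets $\Gamma\cap\cL_\iota^+\cap F^{-1}(\Gamma^\iota)$ with $\Gamma$, $\Gamma^\iota$ admissible and $\pm\log|\det H_\iota|>0$. Condition (C2) with $G=2I$ gives a leg with $\|H_\iota\|<1$, and with $G=I/2$ a leg with $\|H_\iota^{-1}\|<1$. By \eqref{e.disc}, every admissible disc thus contains a member of each family. The theorem applies when $\eps'$ is small.

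The resulting set carries an ergodic measure of positive entropy. The $g$-orbit of its support is the required set.

\subsection{The $C^{1+\alpha}$ statement}
On a small $C^{1+\alpha}$-neighborhood of $g_0$, the bundle $E^\cc$ is H\"older with uniform constant and exponent. Indeed, $E^\uu\oplus E^\cc$ and $E^\cc\oplus E^\sss$ are exponentially fast limits of the iterates of coordinate planes, whose H\"older constants grow at most exponentially; see \cite[\S6.1]{BS}.

Extending $A$ entry by entry, we may therefore assume that it has modulus of continuity $\omega(\rho)=\min(2\eps',C\rho^\beta)$ on each leg, with $C,\beta>0$ uniform. If $\eps'$ is small, then
\begin{equation}\label{e.dini}
8\sum_{t\ge1}\omega(3\cdot2^{-t})\le\kappa .
\end{equation}

Fix a sequence of colors with dense orbit under the shift, and an admissible disc $\Gamma_0$. We construct legs $\iota_n$ of these colors such that the discs $\Gamma_{n+1}=\Gamma_n^{\iota_n}$ are admissible. For $x\in\Gamma_n$ and $j\le n$, let $x_j\in\Gamma_j$ be its preimage and put $G_j(x)=A(x_{j-1})\cdots A(x_0)$. We also require that $G_j(x)\in\cG$ for all such $x$ and $j$.

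Assume this up to step $n$. For $x,x'\in\Gamma_n$,
$$
G_n(x)^{-1}G_n(x')-I=\sum_{j<n}G_{j+1}(x)^{-1}\big(A(x'_j)-A(x_j)\big)G_j(x').
$$
The points $x_j,x'_j$ lie in one leg, at distance at most $3\cdot2^{j-n}$. So \eqref{e.dini} gives $\|G_n(x)-G_n(x')\|\le\kappa$. Pick $x^*\in\Gamma_n$, and choose $\iota_n$ by (C2) for the pair $(z(\Gamma_n),G_n(x^*))$. By \eqref{e.disc}, $\Gamma_{n+1}$ is admissible. On it, $G_{n+1}$ is within $4\kappa$ of $H_{\iota_n}G_n(x^*)$, hence lies in $\cG$. This completes the induction.

By compactness, some $x\in\Gamma_0$ has $F^n(x)\in\Gamma_n$ for all $n$. All products of $A$ along segments of its orbit, and their inverses, have norm at most $4$. The same holds on its $\omega$-limit set, which lies in $\Lambda$. The colors give a semiconjugacy from this set onto the full $2$-shift. Its $g$-orbit is the required chain transitive set. \qed

\section{From nondominated classes to covering configurations: proof of Theorem~\ref{t.main}}\label{s.create}

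In this section perturbations are arbitrarily $C^1$-small. Invariant manifolds of a periodic point mean those of its orbit. Partially hyperbolic splittings have dimensions $(a,k,d-b)$.

\subsection{Perturbation tools}
\begin{enumerate}[label=(T\arabic*),leftmargin=*]
\item \cite{BC,ABCDW}; see also \cite[\S2.5]{WZ}. For generic $f$, the chain recurrence class of a periodic point $p$ is its homoclinic class, and the indices of the periodic points in it form an interval. Any two of these points stay in a common chain recurrence class for all nearby maps. If the class is nontrivial, it is a Hausdorff limit of periodic orbits with simple spectrum that are homoclinically related to $p$.

\item \cite{Ha,BC}. If two hyperbolic periodic points $p,q$ lie in a common chain recurrence class for all nearby maps, then a perturbation makes $W^\un(q)$ meet $W^\st(p)$.

\item \cite[Theorem~4.11]{BB} and \cite{Go}; see \cite[\S2.4]{WZ}. For each neighborhood of $f$ there are $T,\ell$ as follows. Consider a hyperbolic periodic orbit of period at least $\ell$, with no $T$-dominated splitting of index $j$ for $a<j<b$, and with $\chi_{a+1},\dots,\chi_b$ of the same sign. Then a perturbation in that neighborhood, supported near the orbit, replaces these exponents by their mean, keeps the other exponents, and preserves a given homoclinic relation.

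\item Franks' lemma \cite{Fr}: a small change of the derivative on a finite set is realized by a perturbation supported near that set and affine around it.

We also use a variant. Let $W^\pm$ be local strong unstable and strong stable manifolds of a periodic point (possibly the full ones). Let $L$ be a linear map close to the return derivative and preserving their tangent spaces. Then a perturbation supported near the point makes the return map equal to $L$ in a chart, and keeps $W^\pm$ invariant. To see this, interpolate on a tiny ball in a chart that straightens $W^\pm$. The size of the perturbation is of the order of the change of derivative. Given connecting orbits in $W^\pm$ survive, and smoothness is preserved.

\item Consider finitely many periodic orbits with partially hyperbolic splittings, and finitely many orbits connecting them. Their union is partially hyperbolic after a generic change of the derivative at one point of each connecting orbit, since only finitely many transversality conditions are required. Partial hyperbolicity persists for nearby invariant sets of nearby maps, and compact parts of strong manifolds vary continuously \cite{HPS}.
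\end{enumerate}

\subsection{A neutral periodic point}

\begin{lemm}\label{l.conformal}
After a perturbation, any $f\in\cU$ has hyperbolic periodic points $p,q$ of indices $b$ and $a$, lying in $C_g$ for all nearby $g$, whose orbits are partially hyperbolic and whose center return maps are conformal for suitable inner products.
\end{lemm}

\begin{proof}
Take $f$ generic. By (T1), $C_f$ contains saddles of indices $b$ and $a$, and is a Hausdorff limit of periodic orbits with simple spectrum related to either one. The periods tend to infinity. These orbits eventually have no $T$-dominated splitting of index $j\in(a,b)$, since such a splitting would pass to $C_f$.

Apply (T3) to one orbit of each index. The center exponents become equal, and the gaps $\chi_a>\chi_{a+1}$ and $\chi_b>\chi_{b+1}$ remain.

A real matrix whose eigenvalues have a common modulus is a limit of such matrices with distinct eigenvalues. Indeed, in its real Schur form, pair the equal real eigenvalues into $2\times2$ blocks, make these blocks nonreal, and vary the arguments. The approximating matrices are conformal for some inner product. Conclude with (T4).
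\end{proof}

Call a compact partially hyperbolic set \emph{linked} if, for each of its points $x$, the manifold $W^\uu(x)$ meets $W^\st(q)$ transversely and $W^\sss(x)$ meets $W^\un(p)$ transversely. By (T5), nearby invariant sets of nearby maps are also linked. A chain transitive linked set lies in $C_g$, because there are pseudo-orbits from it to $q$ and from $p$ to it.

Call a partially hyperbolic periodic point \emph{neutral} if its center return map is orthogonal for some inner product.

\begin{lemm}\label{l.neutral}
A further perturbation creates a neutral periodic point $o$ with linked orbit.
\end{lemm}

\begin{proof}
By (T2), create a point of $W^\un(p)\cap W^\st(q)$ and make it transverse. Then create a point of $W^\un(q)\cap W^\st(p)$. By (T4), restore conformality and make the return maps at $p$ and $q$ linear. Their center parts are $e^\beta O_p$ and $e^{-\gamma}O_q$, with $\beta,\gamma>0$ and $O_p,O_q$ orthogonal. By (T5) we may assume that the cycle formed by these four orbits is partially hyperbolic.

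In the linear chart at $p$, with unstable and stable coordinates, the cycle enters at a point $(0,s_0)$ and leaves at a point $(w_0,0)$. If $(L_\un,L_\st)$ is the return map, the orbit of $(L_\un^{-n}w_0,s_0)$ reaches $(w_0,L_\st^ns_0)$ after $n$ returns. There is a similar segment with $m$ returns near $q$.

Together with the two transitions, these segments form a periodic pseudo-orbit. It has two jumps, which are located near isolated points of the cycle and tend to zero as $n,m\to\infty$. Close it by two local perturbations.

The resulting orbit is partially hyperbolic with uniform constants and passes arbitrarily near $p$ and $q$, so it is linked. In the linear charts, identify its center bundle with the center coordinate plane by projection. Its center return map is
$$
T_1\,e^{-m\gamma}O_q^m\,T_2\,e^{n\beta}O_p^n,
$$
with $T_1,T_2$ in a fixed compact subset of $\mathrm{GL}(k,\RR)$. Choose $|n\beta-m\gamma|\le\beta$. The map is then $O\,e^S\,O_p^n$, with $O$ orthogonal and $S$ symmetric and bounded. After the $t$-th return near $p$, insert the factor $O_p^{t-n}e^{-S/n}O_p^{n-t}$ on the center, for $t=1,\dots,n$. These factors tend to the identity, and they cancel $e^S$. Realize them by (T4), keeping the strong bundles.
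\end{proof}

\begin{lemm}\label{l.connection}
After a further perturbation, the map is $C^\infty$, the point $o$ is neutral, and there is a nonperiodic $y\in W^\uu(o)\cap W^\sss(o)$ whose orbit closure is partially hyperbolic and linked.
\end{lemm}

\begin{proof}
Multiply the center return map by $1+\tau$, with $\tau>0$ small, so that $o$ becomes hyperbolic. By (T2), create a point $y_0\in W^\un(q)\cap W^\st(p)$.

Since the orbit of $o$ is linked, the inclination lemma gives points $y_1\in W^\uu(o)$ and $y_2\in W^\sss(o)$ arbitrarily near $y_0$. The backward orbit of $y_1$ follows that of $y_0$, and then a fixed orbit from $o$ to $q$. It therefore avoids a fixed ball around $y_0$. The same holds for the forward orbit of $y_2$.

Approximate the map by a smooth one and push $y_1$ to $y_2$ inside this ball. Then make $o$ neutral again by (T4), at a cost $O(\tau)$, and apply (T5). The new orbit lies in the strong manifolds of $o$, so its closure is linked.
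\end{proof}

\subsection{Building the configuration}

\begin{prop}\label{p.build}
Let $f$ be $C^\infty$, with a neutral point $o$ and a nonperiodic point $y\in W^\uu(o)\cap W^\sss(o)$ whose orbit closure $\Xi$ is partially hyperbolic. For each $\eps>0$, a perturbation $g_0$ of $f$ has an $\eps$-covering configuration whose legs stay arbitrarily near $\Xi$ until they return.
\end{prop}

\begin{proof}
By (T4), assume that the return map at $o$ is $L=(L^\un,O,L^\st)$ in a smooth chart, with $O$ orthogonal, $\|(L^\un)^{-1}\|<1$ and $\|L^\st\|<1$. The orbit of $y$ contains points $y^-=(u_0,0,0)$ and $y^+=(0,0,s_0)=f^\ell(y^-)$. Let $T=Df^\ell(y^-)$.

Take $y^\pm$ very near $o$, where the splitting of $\Xi$ is nearly the coordinate one. Small changes of the derivative at the two ends of the transition make $T$ block diagonal: $T=(T^\un,T^\cc,T^\st)$. As in Lemma~\ref{l.neutral}, cancel the symmetric polar factor of $T^\cc$ along many further returns of $y^+$, and replace $y^+$ by a later return. Then $T^\cc$ is orthogonal. Finally, make $f^\ell$ affine near $y^-$. All this uses (T4), and leaves the return map linear near the remaining points of $\Xi$ in the chart.

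Consider the box $\{|u|\le\rho,\ |z|\le2\rho_\cc,\ |s-s_0|\le\rho\}$, with $\rho_\cc\ll\rho$ small. For large $n$, the points with $|T^\un((L^\un)^nu-u_0)|\le\rho$ form a leg, whose first return to the box is
$$
(u,z,s)\mapsto\big(T^\un((L^\un)^nu-u_0),\ T^\cc O^nz,\ s_0+T^\st(L^\st)^ns\big).
$$
Different values of $n$ give disjoint legs. After rescaling they satisfy (C1), with orthogonal center maps. Before returning they stay near $\Xi$ and outside a larger box around $y^+$.

For $(z,G)\in\cK$ and small $\tau>0$, set $H=(GG^{\mathsf T})^{-\tau}$ and $t=(1-\tau)z-Hz$. The singular values of $HG$ are those of $G$ raised to the power $1-2\tau$. Hence $(Hz+t,HG)\in\inte\cK$. By compactness, finitely many such pairs $(H_i,t_i)$, all $O(\tau)$-close to $(I,0)$, suffice for all of $\cK$.

Assign to each pair two legs, one of each color. Let $w_i$ be a compactly supported vector field on $\RR^k$, of $C^1$ norm $O(\tau)$, equal to $(H_i-I)z+t_i$ near $2\DD^k$. Let $\psi_\iota(u,s)$ be bump functions with disjoint supports, equal to $1$ near the respective legs. Define
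$$
h(u,z,s)=\Big(u,\ z+\rho_\cc\sum_\iota\psi_\iota(u,s)\,w_{i(\iota)}(z/\rho_\cc),\ s\Big).
$$
The $C^1$ distance from $h$ to the identity is $O(\tau)+O(\rho_\cc)$, and $\rho_\cc$ is chosen last. For $g_0=f\circ h$, the rescaled center maps are $z\mapsto H_iz+t_i$ followed by orthogonal maps. Since $\inte\cK$ is $\mathrm O(k)$-invariant, (C2) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Lemmas~\ref{l.conformal}--\ref{l.connection} and Proposition~\ref{p.build} give a $C^1$-dense set $\cD\subset\cU$ of smooth maps with an $\eps$-covering configuration. For nearby $g$ the set $\hat\Lambda_g$ is linked. The sets provided by Theorem~\ref{t.criterion} therefore lie in $C_g$. The measure in (b) comes from the variational principle.
\end{proof}

\section{A game on products of matrices}\label{s.game}

All linear maps in this section act between $d$-dimensional Euclidean spaces. For an invertible $A$ with singular values $\sigma_1\ge\dots\ge\sigma_d$, put
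$$
\Phi_i(A)=\log\|\wed^iA\|,\qquad \Delta_i(A)=\log\frac{\sigma_i}{\sigma_{i+1}}=(2\Phi_i-\Phi_{i-1}-\Phi_{i+1})(A).
$$
The \emph{defect} of a product is $\df_i(Q,P)=\Phi_i(Q)+\Phi_i(P)-\Phi_i(QP)\ge0$. By subadditivity of $\Phi_{i\pm1}$,
\begin{equation}\label{e.super}
\Delta_i(QP)\ge\Delta_i(Q)+\Delta_i(P)-2\df_i(Q,P).
\end{equation}
Multiplying by a map $H$ with $\|H-I\|\le1/2$ changes each $\Phi_i$ by less than $d$, and each $\Delta_i$ by less than $2$.

\subsection{Aligned products}

\begin{defi}[Alignment]
A pair $(B,B')$ is \emph{$\Theta$-aligned at $i$} if $\df_i(B',B)<\Theta$ and $\Delta_i(B),\Delta_i(B')>4\Theta+10$. It is \emph{$\Theta$-aligned} if this holds for all $1\le i<d$. It is aligned \emph{with margin} if these inequalities hold with $\Theta-1$ and $4\Theta+11$ as their right-hand sides.
\end{defi}

The next lemma is a form of the avalanche principle \cite{GS}.

\begin{lemm}\label{l.cone}
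Let each pair $(B_t,B_{t+1})$ of a sequence be $\Theta$-aligned at $i$. Then, for $l\le t<l'$,
$$
\df_i(B_{l'}\cdots B_{t+1},\,B_t\cdots B_l)\le2\Theta+4,\qquad \Delta_i(B_{l'}\cdots B_l)\ge l'-l+1 .
$$
\end{lemm}

\begin{proof}
Let $\theta=e^{-\Theta}$ and $L_t=\wed^iB_t/\|\wed^iB_t\|$. Write $L_t=\langle\cdot,v_t\rangle u_t+E_t$, where $u_t,v_t$ are the top singular vectors. Then $\|E_t\|=e^{-\Delta_i(B_t)}\le e^{-10}\theta^2$. From $\|L_{t+1}L_t\|\ge\theta$ we get $|\langle u_t,v_{t+1}\rangle|\ge0.99\,\theta$.

Let $\cC_t(c)=\{w\ne0:|\langle w,v_t\rangle|\ge c\,\theta|w|\}$. If $w\in\cC_t(1/4)$, then $L_tw$ is a nonzero multiple of $u_t+e$, with $e\perp u_t$ and $|e|\le\theta/100$. In particular $L_tw\in\cC_{t+1}(3/4)$.

Let $\Pi=L_{l'}\cdots L_l$, and let $w\in\cC_l(3/4)$ be a unit vector. The ball of center $w$ and radius $\theta/3$ lies in $\cC_l(1/4)$. On this ball the functional $\xi=\langle\Pi\,\cdot,u_{l'}\rangle$ does not vanish, so $|\xi|\le2|\xi(w)|$ there. Also $|\Pi w'|\le1.01|\xi(w')|$ for $w'$ in the ball. Thus $|\Pi w'|\le2.02|\Pi w|$ on the ball, and consequently
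$$
|\Pi w|\ge\tfrac\theta7\|\Pi\| .
$$
Apply this to the two factors of the product, starting from $v_l$. Since $\log49<4$, the bound on the defect follows. The bound on $\Delta_i$ then follows from \eqref{e.super}.
\end{proof}

\begin{lemm}\label{l.sep}
Given $\sK,L,\Theta$, there is $C$ with the following property. Let $A_0,\dots,A_{n-1}$ satisfy $\|A_t^{\pm1}\|\le\sK$, and cut this sequence into pieces of length at most $L$. Suppose that, apart from the first and last pieces, the products over consecutive pieces are $\Theta$-aligned. Write $A[t,t')=A_{t'-1}\cdots A_t$. Then for all $i$ and $t\le t'\le t''$,
$$
\Delta_i(A[t,t''))\ge\frac{t''-t}L-C,\qquad \df_i\big(A[t',t''),A[t,t')\big)\le C .
$$
\end{lemm}

\begin{proof}
Moving an endpoint by at most $L$ changes each $\Phi_i$ by at most $dL\log\sK$. Apply Lemma~\ref{l.cone} to the complete pieces.
\end{proof}

\subsection{The game}
Start with a sequence $A_1,\dots,A_n$. In a \emph{move}, we choose a time $t$ and a linear map $R$ of rank at most one. An opponent then replaces the current $t$-th entry $A'_t$ by $A'_t+R$ or by $A'_t-R$.

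We can \emph{force} a property if we have a strategy that reaches it in a bounded number of moves, whatever the opponent does. The strategy has \emph{budget} $\delta$ if all its positions have the form $A'_t=A_tH_t$ with $\|H_t-I\|<\delta$. Budgets are always at most $1/2$. A move on a product of consecutive entries can be played as a move on its first factor, with the same budget.

\begin{lemm}[Gluing]\label{l.glue}
For each $\delta$ there is $\Theta(\delta)$ such that, for any invertible $P,Q$, moves on $Q$ with budget $\delta$ can force $\df_i(Q',P)<\Theta(\delta)$ for all $i$.
\end{lemm}

\begin{proof}
By the singular value decomposition there are orthogonal maps $U,V$ such that, for every $H$,
$$
\|\wed^i(QHP)\|\ge|m_i(VHU)|\,\|\wed^iQ\|\,\|\wed^iP\|,
$$
where $m_i$ is the $i$-th leading principal minor. Given a matrix $S$, in $d^2$ moves we reach one of the matrices $H=I+(\pm S_{jl})$. The product of the $m_i(VHU)$, over all $i$ and all choices of signs, is a nonzero polynomial in $S$. Choose $S$ with $\sum|S_{jl}|<\delta$ at which it does not vanish. Compactness of $\mathrm O(d)^2$ gives a uniform lower bound for the minors.
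\end{proof}

\begin{prop}[Opening all gaps]\label{p.game}
For all $d$, $\delta$ and $G>0$ there is $N(d,\delta,G)$ such that, for any sequence of $n\ge N(d,\delta,G)$ invertible maps, we can force $\Delta_i(A'_n\cdots A'_1)>G$ for all $i$, with budget $\delta$.
\end{prop}

\begin{proof}
We use induction on $d$, the case $d=1$ being empty. Each entry will take part in at most four rounds of budget $\delta_0=\delta/8$, so the total budget is at most $\delta$. Set
$$
\Theta=\Theta(\delta_0),\qquad \tau=e^{-2\Theta-4},\qquad \delta_1=\tau\delta_0/2,\qquad n_1=\max_{j<d}N(j,\delta_1,G),
$$
where $n_1\ge2$ may be assumed. Let $G_1$ be a large number, to be fixed at the end.

\smallskip\noindent\emph{Step 1: one gap.}
We claim that for some $N_1$, on any $N_1$ maps we can force $\max_j\Delta_j>G_1$. Write $\cond=\sigma_1/\sigma_d$, so that $\sum_j\Delta_j=\log\cond$. Fix a large $\Omega$, and let $P_t=A_t\cdots A_1$.

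If $\cond P_t\ge\Omega$ for some $t$, glue the remaining product to $P_t$ and use \eqref{e.super}.

Otherwise put $s=\delta_0/(2\Omega)$, fix a unit vector $e$, and let $M_0=I$. Suppose that the perturbed product up to time $t$ is $P_tM_t$. Let $v=M_te/|M_te|$, choose a unit vector $w\perp v$, and put $X=\langle\cdot,v\rangle w$. Play $H_{t+1}=I\pm sP_tXP_t^{-1}$. Then $M_{t+1}=(I\pm sX)M_t$, and for \emph{both} signs,
$$
\det M_{t+1}=1,\qquad |M_{t+1}e|^2=(1+s^2)|M_te|^2 .
$$
The final product has $\cond\ge(1+s^2)^{N_1/2}/\Omega$. This proves the claim.

\smallskip\noindent\emph{Step 2: a common index.}
Take $N=(d-1)n_1N_1$. A longer sequence is reduced to this length by multiplying its last entries together. Play Step 1 on each group of $N_1$ entries. Some index $j$ succeeds in $n_1$ of the groups.

Cut the sequence into $n_1$ blocks, each containing one of these groups. In each block, glue the group to what precedes it, and glue what follows it to the result. Then glue each block to the previous one, in chronological order. By \eqref{e.super}, the block products $B_1,\dots,B_{n_1}$ satisfy
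$$
\Delta_j(B_t)>G_1-4\Theta-4,\qquad \df_j(B_{t+1},B_t)<\Theta .
$$
For large $G_1$, they are $\Theta$-aligned at $j$.

\smallskip\noindent\emph{Step 3: an invariant splitting.}
Write $\Pi=B_{n_1}\cdots B_1=Q_tP_t$, where now $P_t=B_t\cdots B_1$. Let $E_0$ be spanned by the first $j$ right singular vectors of $\Pi$, and let $F_0=E_0^\perp$. Put $E_t=P_tE_0$ and $F_t=P_tF_0$. Note that $E_{n_1}\perp F_{n_1}$.

Let $e_0$ be a unit $j$-vector spanning $\wed^jE_0$. Put $e_t=\wed^jP_t\,e_0$ and $\xi_t=\langle\wed^jP_t^{-1}\,\cdot,e_0\rangle$. Then $\xi_t(e_t)=1$ and $|e_{n_1}|=1/|\xi_{n_1}|=\|\wed^j\Pi\|$. Lemma~\ref{l.cone} gives
$$
|e_t||\xi_t|\le\frac{\|\wed^jP_t\|\,\|\wed^jQ_t\|}{\|\wed^j\Pi\|}\le\frac1\tau,\qquad |e_t|\ge\frac{\|\wed^j\Pi\|}{\|\wed^jQ_t\|}\ge\tau\|\wed^jP_t\| .
$$
The number $1/(|e_t||\xi_t|)$ is the Jacobian of the orthogonal projection $E_t\to F_t^\perp$. So the sine of the angle between $E_t$ and $F_t$ is at least $\tau$.

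The second inequality and Lemma~\ref{l.cone} give $|e_t|/|e_{t-1}|\ge\tau^2\|\wed^jB_t\|$. Hence the least singular value of $B_t|_{E_{t-1}}$ is at least $\tau^2\sigma_j(B_t)$. For a unit vector $w\in F_{t-1}$,
$$
\tau|B_tw||e_t|\le|B_tw\wedge e_t|\le\|\wed^{j+1}B_t\|\,|e_{t-1}| .
$$
Hence $\|B_t|_{F_{t-1}}\|\le\tau^{-3}\sigma_{j+1}(B_t)$.

\smallskip\noindent\emph{Step 4: induction.}
Play the lower-dimensional strategies, with budget $\delta_1$, on the restrictions of the $B_t$ to $E$ and to $F$. Extend each move by zero on the complementary space. By the angle bound, this has budget $2\delta_1/\tau=\delta_0$.

In each new block, the least singular value on $E$ exceeds the norm on $F$ by a factor at least $\tau^5e^{G_1-4\Theta-4}/3$. Choose $G_1$ so that this factor exceeds $e^G$. The splitting is orthogonal at both ends. So the singular values of the new product are those on $E$ followed by those on $F$, and all the gaps exceed $G$.
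\end{proof}

\section{From strategies to diffeomorphisms}\label{s.real}

Embed $M$ in some $\RR^\nu$, use the induced metric, and let $\pr$ be the nearest point projection from a tubular neighborhood. We compare linear maps between tangent spaces by extending them by zero on the normal spaces.

Fix $f_*\in\Diff^1(M)$, and a neighborhood $\cB$ of it in $C^1(M,M)$ consisting of diffeomorphisms with $\|Dg^{\pm1}\|\le\sK$, where $\sK\ge2$. All perturbation sizes below are small enough for the maps to stay in a closed ball contained in $\cB$.

\subsection{Rare sets}

\begin{defi}[Rare set]
A set $Z$ is \emph{$\eta$-rare} for a homeomorphism $g$ if $\mu(\overline Z)<\eta$ for every $g$-invariant measure $\mu$.
\end{defi}

By compactness of the space of measures, a neighborhood of $\overline Z$ is then $\eta$-rare for all homeomorphisms $C^0$-close to $g$. We use this stability repeatedly.

\begin{lemm}[General position]\label{l.position}
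Let $g$ be a Lipschitz homeomorphism of $M$, let $\Sigma$ be a compact subset of a finite union of smooth hypersurfaces, and let $\eta>0$. There is a diffeomorphism $\theta$, arbitrarily $C^1$-close to the identity, such that $\Sigma$ is $\eta$-rare for $\theta\circ g$.
\end{lemm}

\begin{proof}
Fix an integer $T>d/\eta$. The polynomial maps $u:\RR^\nu\to\RR^\nu$ of degree at most $T$ form a space of finite dimension $m$. For small $u$, define $\theta_u(y)=\pr(y+u(y))$.

If $n\le T$ and $y_1,\dots,y_n$ are distinct, the map $u\mapsto(\theta_u(y_t))_t\in M^n$ is a submersion, by interpolation. So the solutions of the equations $\theta_u(y_t)=z_t$ are covered by countably many smooth parametrizations $u=\psi(y,z,w)$, with $w\in\RR^{m-nd}$.

Consider an orbit segment $x_0,\dots,x_{T-1}$ of $\theta_u\circ g$, made of distinct points, of which $d+1$ lie in $\Sigma$. It gives a solution with $n=T-1$, $y_t=g(x_{t-1})$ and $z_t=x_t$. The tuple $(x_t)$ lies in a finite union of manifolds of dimension $Td-(d+1)=nd-1$. Therefore $u$ lies in a countable union of Lipschitz images of $(m-1)$-dimensional sets, which is a null set.

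A periodic orbit of least period $n\le T$ that meets $\Sigma$ also has $nd-1$ parameters, and again confines $u$ to a null set. So for almost every $u$, any $T$ consecutive points of an orbit visit $\Sigma$ at most $d$ times. Then $\mu(\Sigma)\le d/T$ for every invariant $\mu$.
\end{proof}

\subsection{Corrugations}
A \emph{chain} of length $n$ consists of points $x_0,\dots,x_n$ and linear maps $A_t:T_{x_t}M\to T_{x_{t+1}}M$. The \emph{$g$-chain} of $x$ is given by $x_t=g^t(x)$ and $A_t=Dg(x_t)$.

\begin{prop}[Realization]\label{p.real}
Let $g$ be a diffeomorphism and $\varrho:M\to(0,\infty)$ a continuous function. Consider finitely many compact sets $Y_j$ and integers $n_j$ such that the floors $g^t(Y_j)$, $0\le t<n_j$, are pairwise disjoint. Let $\cW_j$ be an open set of chains of length $n_j$. Suppose that the $g$-chain of each $x\in Y_j$ can be forced into $\cW_j$ through positions satisfying
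\begin{equation}\label{e.allowed}
\|A_t-Dg(x_t)\|<\varrho(x_t)\quad\text{for all }t .
\end{equation}
Then for each $\eta>0$ there are a diffeomorphism $h$, arbitrarily $C^0$-close to $g$ and with $\|Dh-Dg\|<\varrho$, and an open set $Z$ that is $\eta$-rare for $h$, such that the $h$-chain of every $x\in Y_j\setminus Z$ lies in $\cW_j$.
\end{prop}

\begin{proof}
Let $\cW_j^e$ be the set of chains that can be forced into $\cW_j$ in at most $e$ moves, subject to \eqref{e.allowed}. These sets are open and increase with $e$. By compactness, one value of $e$ works for all the $g$-chains.

It is enough to lower $e$ by one, at the cost of an arbitrarily rare open set. Indeed, we then remove this set from the $Y_j$ and repeat, and earlier rare sets stay rare by stability. So suppose that $\|Dh-Dg\|<\varrho$, that the $h$-floors are disjoint, and that the $h$-chains over $Y_j$ lie in $\cW_j^{e+1}$.

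\smallskip\noindent\emph{Tiles.}
Cover the $Y_j$ by finitely many small balls $O_l$, on each of which a single move works. Precisely, each ball is assigned to one $Y_j$, and has a time $t_l<n_j$, a vector $v_l\in\RR^\nu$, and a smooth function $\phi_l$ with no critical point near $h^{t_l}(\overline O_l)$. Writing
$$
R_l(y)=\big(D\pr(h(y))\,v_l\big)\otimes D\phi_l(y),
$$
for every $x\in\overline O_l$ both moves $\pm R_l(h^{t_l}x)$ at time $t_l$ lead into $\cW_j^e$. The balls are small enough for the floors over the union of those assigned to each $Y_j$ to remain disjoint.

By Lemma~\ref{l.position}, after a tiny $C^1$ perturbation of $h$, which preserves these conditions, $\bigcup\partial O_l$ has an $\eta/2$-rare open neighborhood $Z_0$. Put
$$
Q_l=O_l\setminus\bigcup_{l'<l}\overline O_{l'},\qquad Q'_l=\overline Q_l\setminus Z_0 .
$$
The compact sets $Q'_l\subset Q_l$ cover the sets $Y_j\setminus Z_0$, and the floors over the $Q_l$ are pairwise disjoint. Choose smooth functions $0\le\beta_l\le1$, supported in $h^{t_l}(Q_l)$ and equal to $1$ near $h^{t_l}(Q'_l)$.

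\smallskip\noindent\emph{The corrugation.}
For a large $\lambda$ and a real function $\zeta$ with $|\zeta|,|\zeta'|\le1$, define
$$
h_\zeta(y)=\pr\Big(h(y)+\lambda^{-1}\sum_l\beta_l(y)\,\zeta(\lambda\phi_l(y))\,v_l\Big).
$$
Uniformly in $\zeta$, we have $h_\zeta=h+O(1/\lambda)$ and
\begin{equation}\label{e.corr}
Dh_\zeta=Dh+\sum_l\beta_l\,\zeta'(\lambda\phi_l)\,R_l+O(1/\lambda).
\end{equation}
At each point at most one summand is nonzero. Condition \eqref{e.allowed} is convex and is satisfied by $Dh\pm R_l$ on the support of $\beta_l$. So for large $\lambda$ and every $C^1$ profile $\zeta$, the map $h_\zeta$ is a diffeomorphism with $\|Dh_\zeta-Dg\|<\varrho$, with a margin independent of $\zeta$. Fix such a $\lambda$.

Let $\zeta_0(t)=\operatorname{dist}(t,2\ZZ)$. The map $h_{\zeta_0}$ is a uniform limit of uniformly bi-Lipschitz diffeomorphisms, so it is a bi-Lipschitz homeomorphism. Its folds are contained in
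$$
\Sigma=\bigcup_l\big(\operatorname{supp}\beta_l\cap\{\lambda\phi_l\in\ZZ\}\big).
$$
Let $n=\max n_j$. Lemma~\ref{l.position} gives $\theta$, very close to the identity, and an open neighborhood $Z_1$ of $\Sigma$ that is $\eta/(2n)$-rare for $\theta\circ h_{\zeta_0}$.

Only now do we round off the corners of $\zeta_0$. We do so on intervals so short that $Z_1$ stays rare for $h'=\theta\circ h_\zeta$, and $\zeta'(\lambda\phi_l)=\pm1$ on $\operatorname{supp}\beta_l\setminus Z_1$. The open set $Z=Z_0\cup\bigcup_{0\le t<n}h'^{-t}(Z_1)$ is $\eta$-rare for $h'$.

Let $x\in Q'_l\setminus Z$. Along its tower, the $h'$-orbit of $x$ meets the supports of the $\beta$'s only at time $t_l$. At that time $\beta_l=1$ and $\zeta'=\pm1$. By \eqref{e.corr}, its $h'$-chain is as close as we wish to one of the two chains produced by the move. By compactness it lies in $\cW_j^e$.
\end{proof}

\section{Simple spectrum for all measures: proof of Theorem~\ref{t.simple}}\label{s.limit}

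We may assume $d\ge2$, since Morse--Smale diffeomorphisms are dense on the circle. Let $\Per_N(f)$ be the compact set of points of period at most $N$. Say that $x$ is \emph{$(m,\Theta)$-aligned} for $g$ if the pair $(Dg^m(x),Dg^m(g^mx))$ is $\Theta$-aligned.

\subsection{One perturbation}
It is essential in the next statement that the constants depend on the size $\delta$, but not on the rarity $\eta$.

\begin{prop}\label{p.step}
For each $0<\delta<1/\sK$ there are $N,m,\Theta$ with the following property. Given $f$ and an open neighborhood $V$ of $\Per_N(f)$, there is a neighborhood $W$ of $\Per_N(f)$ such that, for all $\eta,\rho>0$, there are a diffeomorphism $g$ and an open set $Z$ satisfying:
\begin{enumerate}[label=\upshape(\roman*)]
\item $g$ is arbitrarily $C^0$-close to $f$, $\|Dg-Df\|<\delta$ on $M$, and $\|Dg-Df\|<\rho$ on $W$;
\item $Z$ is $\eta$-rare for $g$;
\item every $x\notin Z\cup V$ is $(m,\Theta)$-aligned for $g$, with margin.
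\end{enumerate}
\end{prop}

\begin{proof}
Set
$$
\delta_0=\frac\delta{4\sK},\qquad \Theta_0=\Theta(\delta_0)+2d,\qquad N=N(d,\delta_0,4\Theta_0+12),\qquad L=2N+1 .
$$
Let $C$ be given by Lemma~\ref{l.sep} for $\sK,L,\Theta_0$. Take $\Theta=C+2$ and $m>L(C+4\Theta+11)$.

\smallskip\noindent\emph{Markers.}
Choose an open neighborhood $V_0$ of $\Per_N(f)$ with $f^{-t}(\overline V_0)\subset V$ for $0\le t\le2m$. Cover $M\setminus V_0$ by small balls $O_1,\dots,O_s$, each with closure disjoint from its first $N$ iterates. These closures miss $\Per_N(f)$. Choose $W$ with closure disjoint from $f^t(\overline O_l)$ for all $l$ and $0\le t\le L$.

For $g$ that is $C^0$-close to $f$, define
$$
B_l(g)=O_l\setminus\bigcup_{l'<l}\ \bigcup_{|t|\le N}g^t(B_{l'}(g)),\qquad B(g)=\bigcup_lB_l(g).
$$
Distinct visits of an orbit to $B(g)$ are more than $N$ apart. Any $L$ consecutive points of an orbit that lie outside $V_0$ include a visit. Whether $x\in B(g)$ depends only on which balls contain the points $g^t(x)$, $|t|\le sN$.

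Let $\eta'\ll\eta$, to be fixed below. By Lemma~\ref{l.position}, after a tiny $C^1$ perturbation of $f$, the set $\bigcup\partial O_l$ has an $\eta'$-rare open neighborhood $Z_0$. Consider the compact set
$$
X=\{x: f^t(x)\notin Z_0\text{ for all }|t|\le sN+L\}.
$$
For $x\in X$, the set $J(x)=\{t:|t|\le L,\ g^t(x)\in B(g)\}$ is locally constant in $x$. It does not depend on $g$, provided that $g$ is $C^0$-close enough to $f$.

For $N<n\le L$, let $Y_n$ consist of the $x\in X$ such that $0\in J(x)$ and the least positive element of $J(x)$ is $n$. Let $Y_{n',n}\subset Y_n$ consist of those for which the largest negative element is $-n'$. These sets are compact. The floors $g^t(Y_n)$, $0\le t<n$, are pairwise disjoint and miss $\overline W$.

\smallskip\noindent\emph{Opening the gaps.}
Apply Proposition~\ref{p.real} to the sets $Y_n$, with the strategies of Proposition~\ref{p.game}. Take $\varrho\le\delta/4$, equal to $\delta/4$ on the floors and tiny on $W$. We get $g_1$ and an $\eta'$-rare open set $Z_1$ such that
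$$
\Delta_i(Dg_1^n(x))>4\Theta_0+12\qquad\text{for all $i$ and all }x\in Y_n\setminus Z_1 .
$$

\smallskip\noindent\emph{Gluing the blocks.}
Apply Proposition~\ref{p.real} again, to $g_1$ and the sets $Y_{n',n}$ with heights $n$. The target consists of the chains with
$$
\df_i\big(A_{n-1}\cdots A_0,\ Dg_1^{n'}(g_1^{-n'}x_0)\big)<\Theta(\delta_0)\quad\text{for all }i .
$$
By Lemma~\ref{l.glue}, it can be forced by moves on $A_0$ alone. So we may take $\varrho\le\delta/4$, equal to $\delta/4$ on $\bigcup Y_n$, and tiny on $W$ and near all the higher floors over the $Y_n$. We get $g$ and an $\eta'$-rare open set $Z_2$.

For $x\in Y_n$, the map $Dg^n(x)$ is as close as we wish to $Dg_1^n(x)H$, for some $H$ with $\|H-I\|\le1/2$. This costs less than $2$ in each gap. Making the same replacement in the preceding block costs less than $2d$ in each defect.

\smallskip\noindent\emph{Conclusion.}
Let $Z$ be the set of points whose $g$-orbit meets $(M\setminus X)\cup Z_1\cup Z_2$ at some time in $[0,2m]$. It is $\eta$-rare if $\eta'$ is small in terms of $\eta,s,N,m$.

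Let $x\notin Z\cup V$. The segment $x,\dots,g^{2m}(x)$ avoids $V_0$. Cut it at its visits to $B(g)$. The pieces have length at most $L$. Each complete piece starts in some $Y_n\setminus Z_1$, and each junction of two complete pieces lies in some $Y_{n',n}\setminus Z_2$. So consecutive complete pieces are $\Theta_0$-aligned. Lemma~\ref{l.sep} and the choice of $m$ and $\Theta$ give (iii).
\end{proof}

\subsection{Choice of the constants}
Let $f_*$ be a Kupka--Smale diffeomorphism and let $\delta_1>0$ be arbitrarily small. We construct a map with the properties of Theorem~\ref{t.simple} at distance $O(\delta_1)$ from $f_*$. Given $\delta_j$, let $N_j,m_j,\Theta_j$ be the constants of Proposition~\ref{p.step}.

The set $P=\Per_{N_1}(f_*)$ is finite and hyperbolic. Choose an open neighborhood $U_1$ such that $P$ is the maximal invariant set in $\overline U_1$. For any $g$, write $P(g)$ for its maximal invariant set in $\overline U_1$. This set is upper semicontinuous in the $C^0$ topology.

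By the cone criterion there is $\rho_*>0$ with the following property. Let $W$ be a union of balls of radius at most $\rho_*$ centered at the points of $P$. If $g$ is $\rho_*$-close to $f_*$ in the $C^0$ topology and $\|Dg-Df_*\|<\rho_*$ on $W$, then any $g$-invariant subset of $W$ is hyperbolic and has at most one point in each ball.

Choose $\delta_{j+1}\le\delta_j/2$ recursively, with $4\delta_2<\rho_*$, as follows. If a chain of length $2m_j$ with $\|A_t^{\pm1}\|\le\sK$ has its two halves $\Theta_j$-aligned with margin, then every chain $3\delta_{j+1}$-close to it has its two halves $\Theta_j$-aligned. Such a $\delta_{j+1}$ exists by uniform continuity.

Let $C_j$ be the largest of the constants of Lemma~\ref{l.sep} for $(L,\Theta)=(m_l,\Theta_l)$, $l\le j$. Put
$$
c_j=1/\max_{l\le j}m_l,\qquad \eps_j=2^{-j-4}c_j .
$$
Finally choose increasing integers $n_j$, each dividing the next, and numbers $\eta_j>0$, such that
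\begin{equation}\label{e.const}
n_j\ge N_{j+1},\qquad \frac{2C_{j+1}}{n_j}\le\eps_j,\qquad \eta_j\le\min\Big(\frac14,\ \frac1{N_{j+1}},\ \frac{\eps_j}{2\log\sK}\Big).
\end{equation}

\subsection{The sequence of perturbations}
We construct maps $g_0=f_*,g_1,g_2,\dots$ with $\|Dg_j-Dg_{j-1}\|<\delta_j$, together with open sets $Z_j$, $S_j$ and $U_1\supset U_2\supset\cdots$. The set $S_j$ consists of the points that are $(m_j,\Theta_j)$-aligned with margin for $g_j$. We require the following for $g=g_j$.
\begin{enumerate}[label=(H$_j$),leftmargin=*]
\item The set $Z_j$ is $\eta_j$-rare for $g$, and $P(g)\subset U_j$. For each $x\notin Z_j$, the segment $x,\dots,g^{n_j}(x)$ is contained either in $U_j$ or in one of the sets $S_l$, $l\le j$.
\end{enumerate}
By compactness, (H$_j$) is an open condition on $g$ in the $C^0$ topology.

Suppose that $g_{j-1}$ has been constructed. If $j\ge2$, let $U_j$ be the intersection of $U_{j-1}$ with the $1/j$-neighborhood of $P(g_{j-1})$.

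We claim that every periodic orbit of $g_{j-1}$ of period at most $N_j$ lies in $U_j$ or in some $S_l$ with $l<j$. For $j=1$ this is clear. For $j\ge2$, the orbit misses $Z_{j-1}$ because $\eta_{j-1}\le1/N_j$. Since $n_{j-1}\ge N_j$, property (H$_{j-1}$) puts the whole orbit in some $S_l$ or in $U_{j-1}$. In the latter case it lies in $P(g_{j-1})\subset U_j$. This proves the claim.

Hence $\Per_{N_j}(g_{j-1})$ has an open neighborhood $V$ with the following property, for all maps $C^0$-close to $g_{j-1}$. Any orbit segment of length $n_j$ that meets $V$ is contained in $U_j$ or in some $S_l$ with $l<j$.

Apply Proposition~\ref{p.step} with $\delta_j$, this $V$, and $\eta=\eta_j/(n_j+1)$. We obtain $g_j$ and $Z$, and we put $Z_j=\bigcup_{0\le t\le n_j}g_j^{-t}(Z)$. A segment that starts outside $Z_j$ and avoids $V$ lies in $S_j$. So (H$_j$) holds.

At the first step we also take $\rho=\rho_*/2$, shrink $W$ to a union of balls as above, and take $g_1$ so $C^0$-close to $f_*$ that $P(g_1)\subset W$.

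The $C^0$ distances between consecutive maps are at our disposal. Choose them so small that the $C^1$ limit $g=\lim g_j$ satisfies $P(g)\subset W$ and every (H$_j$). We also arrange that the $g$-chains and $g_j$-chains of length $2m_j$ are $3\delta_{j+1}$-close, which is possible since $\|Dg-Dg_j\|\le2\delta_{j+1}$. Then:
\begin{itemize}
\item Every point of $S_j$ is $(m_j,\Theta_j)$-aligned for $g$.
\item $P(g)$ is a finite union of hyperbolic periodic orbits, since $\|Dg-Df_*\|<\rho_*$ on $W$.
\item $\bigcap_jU_j\subset P(g)$, since a limit of points of the sets $P(g_j)$ belongs to $P(g)$.
\end{itemize}

\subsection{End of the proof}
Let $\mu$ be an ergodic measure of $g$ not carried by $P(g)$, and fix $1\le i<d$. Then $\mu(P(g))=0$, so $\mu(U_J)\le1/4$ for some $J$. For $j\ge J$, define
$$
F_j(x)=\begin{cases}0&\text{if }x,\dots,g^{n_j}(x)\in U_J,\\[2pt] n_j^{-1}\Delta_i(Dg^{n_j}(x))&\text{otherwise.}\end{cases}
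$$
Note that $0\le F_j\le2\log\sK$.

If $x\notin Z_J\cup U_J$, then its segment of length $n_J$ lies in some $S_l$ with $l\le J$. Lemma~\ref{l.sep} gives $F_J(x)\ge c_J-C_J/n_J\ge c_J/2$. Therefore
\begin{equation}\label{e.floor}
\int F_J\,d\mu\ge\frac{c_J}4 .
\end{equation}

Now let $j\ge J$, $k=n_{j+1}/n_j$ and $x\notin Z_{j+1}$. We claim that
$$
F_{j+1}(x)\ge\frac1k\sum_{t=0}^{k-1}F_j(g^{tn_j}x)-\frac{2C_{j+1}}{n_j}.
$$
If the segment of length $n_{j+1}$ starting at $x$ lies in $U_J$, then all the values of $F_j$ and $F_{j+1}$ involved vanish. Otherwise it is not contained in $U_{j+1}$, so by (H$_{j+1}$) it lies in some $S_l$ with $l\le j+1$. Lemma~\ref{l.sep} then bounds the defect at each of the $k-1$ cuts by $C_{j+1}$, and \eqref{e.super} gives the claim.

Integrating and using \eqref{e.const}, we obtain
$$
\int F_{j+1}\,d\mu\ge\int F_j\,d\mu-\frac{2C_{j+1}}{n_j}-2\eta_{j+1}\log\sK\ge\int F_j\,d\mu-2\eps_j .
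$$
Since $\sum_{j\ge J}2\eps_j\le c_J/8$, inequality \eqref{e.floor} yields $\int F_j\,d\mu\ge c_J/8$ for all $j\ge J$. By Oseledets' theorem,
$$
\chi_i(\mu)-\chi_{i+1}(\mu)=\lim_{j\to\infty}\frac1{n_j}\int\Delta_i(Dg^{n_j})\,d\mu\ge\frac{c_J}8>0 .
$$
So $\mu$ has simple spectrum. The remaining ergodic measures are carried by the finitely many hyperbolic orbits in $P(g)$. Kupka--Smale diffeomorphisms are dense and $\delta_1$ was arbitrary, so Theorem~\ref{t.simple} is proved. \qed

\begin{proof}[Proof of Corollary~\ref{c.mult}]
On any $M$ there is a smooth diffeomorphism that contains, inside a ball, the product of a planar horseshoe and the identity of $\DD^{d-2}$. Proposition~\ref{p.build} and Theorem~\ref{t.criterion}, with $a=1$ and $b=d-1$, give $m(r)\ge d-2$ for $r>1$. By Ruelle's inequality \cite{Ru}, a measure of positive entropy has a positive and a negative exponent, so $m(r)\le d-2$. Finally, $m(1)\ge1$ by \cite{BBD2}, and $m(1)\le1$ by Theorem~\ref{t.simple}.
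\end{proof}

\end{document}
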